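\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
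\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\Res}{Res}

\title[Unramified icosahedral extensions]{A Power Saving for Unramified Icosahedral Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A totally real field of degree $d$ and discriminant $D$ is shown to have $O(D^{3/2-3/(12d+2)+\eps})$ totally imaginary $A_5$-extensions that are unramified at all finite places. The same saving holds for the dimension of the space of Hilbert cusp forms of weight one and full level. This extends Duke's theorem from growing level to growing base field. The proof uses an amplified inequality of Kuznetsov type which is uniform in the field.
\end{abstract}

\maketitle

\section{Introduction}

Class field theory describes the unramified abelian extensions of a number field, and the class number formula bounds how many there are. Repeated use of these two facts bounds the number of unramified extensions with a given solvable Galois group. The first group for which they give no information is $A_5$. Unramified $A_5$-extensions do occur. In Artin's classical example, the splitting field of $x^5-x-1$ is a totally imaginary $A_5$-extension of $\Q(\sqrt{2869})$ in which no finite prime ramifies.

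A well-known conjecture says that there are $O_{n,\eps}(|\Delta|^\eps)$ number fields of degree $n$ and discriminant $\Delta$ (see \cite{PTW}). It predicts that a field of fixed degree and discriminant $D$ has only $O(|D|^\eps)$ unramified $A_5$-extensions. This is far out of reach. As with torsion in class groups, the first question is whether one can save a power over the size of a natural family containing the objects to be counted.

Let $K$ be a totally real field of degree $d$ and discriminant $D$. We denote by $\RR(K)$ the set of conjugacy classes of continuous homomorphisms
\[
r:\Gal(\overline K/K)\to\PGL_2(\C)
\]
which are unramified at all finite places, are non-trivial on every complex conjugation, and have image isomorphic to $A_4$, $S_4$ or $A_5$. Every totally imaginary $A_5$-extension of $K$ that is unramified at all finite places is cut out by an element of $\RR(K)$. By the work of Langlands, Tunnell and Pilloni--Stroh \cite{La,Tu,PS} on the Artin conjecture, these homomorphisms give rise to Hilbert cusp forms of weight one. The Hilbert modular group has covolume $\asymp_d D^{3/2}$, and the bound that corresponds to the size of the family is
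\begin{equation}\label{eq:trivial}
|\RR(K)|\ll_{d,\eps}D^{3/2+\eps}.
\end{equation}
Weight one is not isolated in the tempered spectrum, so the trace formula gives no dimension formula with which to improve on this.

Over a fixed base field the analogous problem has a long history. Duke \cite{Du} proved that there are $O(q^{11/12+\eps})$ newforms over $\Q$ of weight one, prime level $q$ and quadratic character. Michel and Venkatesh \cite{MV} replaced his large sieve inequality by the Kuznetsov formula and Weil's bound, and reached the exponent $6/7$. Kl\"uners \cite{Kl} obtained better bounds for octahedral forms by class field theory, and Bhargava and Ghate \cite{BG} counted these forms on average. Recently Alberts \cite{Al} used Serre's modularity conjecture to count other non-solvable extensions of $\Q$. For lattices whose field of definition varies, Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM} proved power savings for the multiplicities of non-tempered representations. These do not apply to weight one, and we know of no earlier power saving in \eqref{eq:trivial}.

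In this paper we obtain such a saving for every totally real field.

\begin{thm}\label{thm:main}
Let $K$ be a totally real field of degree $d$ and discriminant $D$, and let $\eps>0$. Then
\[
|\RR(K)|\ll_{d,\eps}D^{\frac32-\frac{3}{12d+2}+\eps}.
\]
In particular, a real quadratic field has $O_\eps(D^{18/13+\eps})$ totally imaginary $A_5$-extensions that are unramified at all finite places.
\end{thm}

The saving depends on $d$ only because $K$ might have few prime ideals of small norm. The same obstacle appears in the work of Ellenberg and Venkatesh \cite{EV} on class groups. Let $\pi_K(P)$ be the number of prime ideals of norm at most $P$. Theorem \ref{thm:main} is a special case of the following estimate.

\begin{thm}\label{thm:P}
Let $K$ be as above, and let $P\ge2$ be such that $\pi_K(P)\geq1$. Then
\[
|\RR(K)|\ll_{d,\eps}(DP)^\eps\Big(\frac{D^{3/2}}{\pi_K(P)}+P^6\Big).
\]
\end{thm}

When there are as many small primes as expected, this gives the covolume to the power $6/7$.

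\begin{thm}\label{thm:97}
\leavevmode
\begin{enumerate}
\item[(a)] Let $0<\eta\le1/2$. If $\zeta_K(s)$ has no zeros with $\Re s>1-\eta$, then $|\RR(K)|\ll_{d,\eta,\eps}D^{9/7+\eps}$.
\item[(b)] There is a set of real quadratic fields, with $O_\eps(X^\eps)$ members of discriminant at most $X$, outside of which every real quadratic field satisfies $|\RR(K)|\ll_\eps D^{9/7+\eps}$.
\end{enumerate}
\end{thm}

A zero-free half-plane for Dirichlet $L$-functions has been announced (see \cite{OAI} and its companion). It would supply the hypothesis of (a) for all abelian $K$. We do not use it.

Here is an outline of the proof of Theorem \ref{thm:P}. The strategy is that of Duke and Michel--Venkatesh. To each $r\in\RR(K)$ we attach a multiplicative function $\lambda_r$ on ideals, which records the Hecke eigenvalues at squares. Since $r$ has finite image, a fixed linear combination of $\lambda_r(\fp),\dots,\lambda_r(\fp^6)$ equals $1$ for every prime $\fp$. Summing over $\fp$ gives an amplifier that is large for all $r$ of a given type at once. We bound its mean square by positivity and an estimate for sums of Kloosterman sums.

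Two points need attention when the field varies. First, $r$ need not come with an unramified linear lift, and we have no control over the central character of a lift. We therefore restrict all forms to $\SL_2$, where twists become invisible and a single Poincar\'e series detects the whole of $\RR(K)$. Secondly, the moduli of the Kloosterman sums run through a fractional ideal, which may be a very skew lattice. The usual count of these moduli by their norms loses a factor $D^{1/2}$. We recover this factor in Lemma \ref{lem:box} by passing to the dual lattice, at the cost of a secondary term that turns out to be harmless.

Finally, we state the consequence for Hilbert modular forms. For a character $\omega$ of the narrow class group of $K$, let $S_1(K,\omega)$ be the space of adelic holomorphic Hilbert cusp forms of parallel weight one, full level and central character $\omega$. Let $h_2$ be the order of the $2$-torsion subgroup of the narrow class group. The underlying locally symmetric space has volume $\asymp_d h_2D^{3/2}$.

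\begin{cor}\label{cor:dim}
We have
\[
\dim S_1(K,\omega)\ll_{d,\eps}h_2\,D^{\frac32-\frac{3}{12d+2}+\eps}.
\]
If $K$ is real quadratic, then $\dim S_1(K,\omega)\ll_\eps D^{18/13+\eps}$.
\end{cor}

\section{Preliminaries}

Implied constants may depend on $d$ and $\eps$, but not otherwise on $K$. The value of $\eps$ may change from line to line.

Let $\OO$ be the ring of integers of $K$, $\fd$ its different and $\A$ its ring of adeles. We write $\Nm$ for the norm, so that $\Nm\fd=D$. At most $d$ prime ideals lie over each rational prime. Hence an integral ideal $\fa$ has $O((\Nm\fa)^\eps)$ divisors, uniformly in $K$.

At a finite place $v$ we denote by $\OO_v$ the valuation ring, by $\varpi$ a uniformiser, by $q$ the size of the residue field, and by $\delta$ a generator of $\fd\OO_v$. Let $\psi=\prod_v\psi_v$ be the standard character of $K\bs\A$. At real places $\psi_v(x)=e(x)=e^{2\pi ix}$. At finite places, $\delta^{-1}\OO_v$ is the largest fractional ideal on which $\psi_v$ is trivial.

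Let $G=\SL_2$, and let $U\subseteq G$ be the upper triangular unipotent subgroup. We put
\[
n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad
t(y)=\begin{pmatrix}y&\\&y^{-1}\end{pmatrix},\quad
a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\quad
w_c=\begin{pmatrix}&-c^{-1}\\c&\end{pmatrix},
\]
and $k_\theta=\left(\begin{smallmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{smallmatrix}\right)$. At a finite place we use the maximal compact subgroups
\[
\widetilde C_v=a(\delta)^{-1}\GL_2(\OO_v)\,a(\delta),\qquad C_v=\widetilde C_v\cap G(K_v).
\]
An element of $G(K_v)$ lies in $U(K_v)t(\varpi^j)C_v$ if and only if its bottom row has the form $\varpi^{-j}(\delta\gamma,z)$ with $\gamma\OO_v+z\OO_v=\OO_v$.

At a real place we take Lebesgue measure on $K_v$, and the measure $y^{-2}\,dx\,dy\,d\theta/2\pi$ on $G(K_v)$ in the coordinates $n(x)t(\sqrt y)k_\theta$. At a finite place we give measure $1$ to $\delta^{-1}\OO_v$ and to $C_v$. Then the image of $t(\varpi^j)C_v$ in $U(K_v)\bs G(K_v)$ has measure $q^{2j}$. For the product measures we have
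\begin{equation}\label{eq:vol}
\vol(K\bs\A)=D^{-1/2},\qquad \vol\big(G(K)\bs G(\A)\big)\asymp D^{3/2}.
\end{equation}
The first quantity is the covolume of $\fd^{-1}$ in $\R^d$. By Siegel's formula, the second is $\zeta_K(2)D^{3/2}$ times a constant depending only on $d$; see \cite[Chapter IV]{vdG}. Conjugation by $a(\delta)$ preserves Haar measure, so our choice of $C_v$ does not affect this formula.

\section{Auxiliary results}

We regard a fractional ideal $\fl$ as a lattice in $\R^d$. Its covolume is $D^{1/2}\Nm\fl$, and its dual lattice is $(\fl\fd)^{-1}$.

\begin{lem}\label{lem:box}
Let $b_v>0$ for each real place $v$, and put $Y=(\Nm\fl)^{-1}\prod_vb_v$. The number $M$ of non-zero $c\in\fl$ with $|c_v|\le b_v$ for all real $v$ satisfies
\[
M\ll YD^{-1/2}+Y^{1/2}D^{1/4}.
\]
\end{lem}

\begin{proof}
Every non-zero $c\in\fl$ has $|\Nm c|\ge\Nm\fl$. Thus $M=0$ if $Y<1$, and a box with sides parallel to the axes and volume less than $\Nm\fl$ contains at most one point of $\fl$. For $Y\ge1$ we can cut our box into $O(Y)$ such boxes. In either case
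\begin{equation}\label{eq:crude}
M\ll Y.
\end{equation}

Now fix a Schwartz function $f\ge0$ on $\R$ such that $f\ge1$ on $[-1,1]$ and $\widehat f$ is supported in $[-1,1]$. Poisson summation gives
\[
M\le\sum_{c\in\fl}\prod_vf(c_v/b_v)=YD^{-1/2}\sum_{\xi\in(\fl\fd)^{-1}}\prod_v\widehat f(b_v\xi_v).
\]
We apply \eqref{eq:crude} to $(\fl\fd)^{-1}$ and the bounds $b_v^{-1}$. This shows that $O(D/Y)$ non-zero $\xi$ contribute, and so $M\ll YD^{-1/2}+D^{1/2}$. Together with \eqref{eq:crude} we obtain
\[
M\ll YD^{-1/2}+\min(Y,D^{1/2})\le YD^{-1/2}+Y^{1/2}D^{1/4}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:sum}
Let $A\ge1$ and $\Nm\fl\ge1/A$. Then
\[
\sum_{\substack{0\ne c\in\fl\\|c_v|\le1\text{ for }v\mid\infty}}|\Nm c|^{-1/2}
\ll A^\eps\Big(\frac{1}{D^{1/2}\,\Nm\fl}+\frac{D^{1/4}}{(\Nm\fl)^{1/2}}\Big).
\]
\end{lem}

\begin{proof}
For every $c$ in the sum and every real $v$ we have $|c_v|\ge|\Nm c|\ge1/A$. The sum therefore splits into $O((\log2A)^d)$ ranges $b_v/2<|c_v|\le b_v$ with $b_v\le1$. Put $B=\prod_vb_v\le1$. By Lemma \ref{lem:box}, such a range contributes
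\[
\ll B^{-1/2}\Big(\frac{B}{D^{1/2}\,\Nm\fl}+\frac{B^{1/2}D^{1/4}}{(\Nm\fl)^{1/2}}\Big),
\]
which is acceptable.
\end{proof}

\section{Kloosterman sums}

Let $v$ be finite, and let $\alpha,\beta,\gamma\in\OO_v$ with $\gamma\neq0$. We define
\[
S_v(\alpha,\beta;\gamma)=\sum_{z\in(\OO_v/\gamma)^\times}\psi_v\Big(\frac{\alpha z+\beta\bar z}{\delta\gamma}\Big),
\]
where $z\bar z\equiv1\pmod\gamma$. The sum equals $1$ if $\gamma$ is a unit. The next bound is classical. We recall the argument because the constant must not depend on $K$.

\begin{lem}\label{lem:weil}
Let $m=v(\gamma)$ and $u=\min(m,v(\alpha),v(\beta))$. Then
\[
|S_v(\alpha,\beta;\gamma)|\le B_v\,q^{(m+u)/2},
\]
where $B_v=2$ if $v\nmid2$ and $B_v\ll1$ if $v\mid2$.
\end{lem}

\begin{proof}
This is trivial if $u=m$. Otherwise, dividing $\alpha,\beta,\gamma$ by $\varpi^u$ divides the sum by $q^u$. So we may assume that $u=0$, and by symmetry that $\alpha$ is a unit. For $m=1$ the sum equals $-1$ if $\varpi\mid\beta$, and otherwise the claim is Weil's bound \cite{We}.

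Let $m\ge2$ and $l=\lfloor m/2\rfloor$. Replace $z$ by $z(1+\varpi^{m-l}x)$ and average over $x$. Only the terms with $\alpha z^2\equiv\beta\pmod{\varpi^l}$ survive. They lie in at most $2q^{v(2)}$ classes modulo $\varpi^l$, each with $q^{m-l}$ elements. This suffices if $m$ is even. It also suffices if $v\mid2$, since then $q\le q^{v(2)}\le2^d$.

In the remaining case $m=2l+1$ and $q$ is odd. If a surviving class exists, then $\beta$ is a unit. Write its elements as $z=z_0(1+\varpi^lx)$, so that
\[
\bar z\equiv\bar z_0(1-\varpi^lx+\varpi^{2l}x^2)\pmod{\varpi^m}.
\]
The sum over the class is then $q^l$ times a quadratic Gauss sum of modulus $q^{1/2}$.
\end{proof}

Let $\fa,\fb$ be non-zero integral ideals, and let $0\ne c\in\fd(\fa\fb)^{-1}$. We define
\[
\Kl(\fa,\fb;c)=\prod_{v<\infty}S_v\big(\varpi^{2v(\fb)},\varpi^{2v(\fa)};\,c\,\varpi^{v(\fa\fb)}\delta^{-1}\big).
\]
This is a Kloosterman sum to the modulus $\fc=c\fa\fb\fd^{-1}$.

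\begin{lem}\label{lem:Klsum}
Let $A=\Nm(\fa\fb)$. Then
\[
\frac1A\sum_{\substack{0\ne c\in\fd(\fa\fb)^{-1}\\|c_v|\le1\text{ for }v\mid\infty}}\frac{|\Kl(\fa,\fb;c)|}{|\Nm c|}
\ll A^\eps\,\frac{A^{1/2}+D^{5/4}}{D^2}.
\]
\end{lem}

\begin{proof}
We have $\Nm\fc=|\Nm c|A/D\le A$. Put $\fe=\fa^2+\fb^2+\fc$. Lemma \ref{lem:weil} and the divisor bound give
\[
\frac{|\Kl(\fa,\fb;c)|}{A\,|\Nm c|}\ll A^\eps\Big(\frac{\Nm\fe}{AD\,|\Nm c|}\Big)^{1/2}.
\]
Since $\fe$ divides $\fa^2$, it takes $O(A^\eps)$ values. For a given $\fe$, the element $c$ lies in $\fl=\fe\fd(\fa\fb)^{-1}$, which has norm $D\,\Nm\fe/A\geq 1/A$. By Lemma \ref{lem:sum}, these $c$ contribute
\[
\ll A^\eps\Big(\frac{\Nm\fe}{AD}\Big)^{1/2}\Big(\frac{A}{D^{3/2}\,\Nm\fe}+\frac{A^{1/2}}{D^{1/4}(\Nm\fe)^{1/2}}\Big)
\le A^\eps\Big(\frac{A^{1/2}}{D^2}+\frac1{D^{3/4}}\Big).\qedhere
\]
\end{proof}

\section{Automorphic forms and Whittaker functions}

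We use the following two results.
\begin{enumerate}
\item[(i)] (Tate; see \cite[\S6]{Se}.) Every continuous homomorphism from $\Gal(\overline K/K)$ to $\PGL_2(\C)$ lifts to a continuous representation with values in $\GL_2(\C)$.
\item[(ii)] (\cite{La,Tu,PS}.) Let $\rho:\Gal(\overline K/K)\to\GL_2(\C)$ be continuous and irreducible, with determinant $-1$ on every complex conjugation. Then there is a cuspidal automorphic representation $\pi(\rho)$ of $\GL_2(\A)$ which corresponds to $\rho$ at every place under the local Langlands correspondence.
\end{enumerate}
In (ii), agreement at almost all places implies agreement at all places by the usual comparison of functional equations; see \cite[\S12]{JL} and \cite{La}.

Let $r\in\RR(K)$, and choose a lift $\rho$. The representation $\Ad\rho$ is the composite of $r$ with $\PGL_2(\C)\cong\SO_3(\C)$. It is irreducible for each of the three possible images, and so $\rho$ is irreducible too. A complex conjugation is sent by $\rho$ to a non-scalar involution, which has determinant $-1$. Hence $\pi=\pi(\rho)$ exists. We now choose a vector $W_v$ in the $\psi_v$-Whittaker model of each $\pi_v$.

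Let $v$ be the place of a prime ideal $\fp$. The decomposition group at $v$ has cyclic image under $r$, so it has abelian image under $\rho$. Therefore $\rho_v\cong\mu_v\otimes(\nu_v\oplus1)$ with characters $\mu_v,\nu_v$ of finite order. As $r$ is unramified, so is $\nu_v$. The number $\xi_\fp=\nu_v(\varpi)$ is a root of unity, whose order is that of the image of Frobenius under $r$. We take
\[
W_v(g)=\mu_v(\det g)W_v^0(g),
\]
where $W_v^0$ is the right $\widetilde C_v$-invariant Whittaker function of the unramified principal series $\pi(\nu_v,1)$ with $W_v^0(1)=1$. Conjugating by $a(\delta)$ reduces us to the familiar formula \cite[\S4.6]{Bu}. It says that $W_v^0(a(\varpi^m))$ vanishes for $m<0$ and that
\begin{equation}\label{eq:CS}
W_v^0(a(\varpi^m))=q^{-m/2}(1+\xi_\fp+\dots+\xi_\fp^m),\qquad m\ge0.
\end{equation}
Define a multiplicative function $\lambda_r$ on integral ideals by
\begin{equation}\label{eq:lambda}
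\lambda_r(\fp^j)=\sum_{|l|\le j}\xi_\fp^{\,l}.
\end{equation}
The restriction of $W_v$ to $G(K_v)$ is right $C_v$-invariant. Since $W_v^0$ has central character $\nu_v$, we get
\begin{equation}\label{eq:Wfin}
W_v(t(\varpi^j))=q^{-j}\lambda_r(\fp^j),\qquad j\ge0.
\end{equation}

At a real place we have $\pi_v=\pi(1,\operatorname{sgn})$, and we take the vector of weight one. It satisfies $W_v(a(y))=y^{1/2}e^{-2\pi y}$ for $y>0$ and $W_v(a(y))=0$ for $y<0$. On $G(K_v)$ it is given by
\begin{equation}\label{eq:Winf}
W_v\big(n(x)t(\sqrt y)k_\theta\big)=e(x)\,y^{1/2}e^{-2\pi y}\,e^{i\theta}.
\end{equation}

Put $W_r=\prod_vW_v$. Let $\phi_r(g)=\sum_{m\in K^\times}W_r(a(m)g)$ be the corresponding cusp form in $\pi$. By \eqref{eq:vol},
\begin{equation}\label{eq:Whit}
\int_{K\bs\A}\phi_r(n(x)g)\psi(-x)\,dx=D^{-1/2}W_r(g).
\end{equation}
In particular, $\phi_r$ does not vanish identically on $G(\A)$. (The element $-1\in G(K)$ acts on it by $(-1)^d$, so $\RR(K)$ is empty when $d$ is odd.) From now on, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(G(K)\bs G(\A))$.

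\begin{lem}\label{lem:norm}
The restrictions to $G(\A)$ of the forms $\phi_r$, $r\in\RR(K)$, are pairwise orthogonal, and $\|\phi_r\|^2\ll D^{1+\eps}$.
\end{lem}

\begin{proof}
Let $r,r'\in\RR(K)$, with lifts $\rho,\rho'$ and automorphic representations $\pi,\pi'$. For $g\in\GL_2(\A)$ let $H(g)$ be the mean value of $\phi_r(xg)\overline{\phi_{r'}(xg)}$ over $x\in G(K)\bs G(\A)$. This function is continuous and left invariant under $G(\A)$ and $\GL_2(K)$. The central characters have finite order, so it is also invariant under the positive real scalars. Via the determinant, $H$ is thus a function on the compact group $\A^\times/K^\times\R_{>0}$.

The Fourier coefficient of $H$ at a character $\chi$ is the mean value of $\phi_r\overline{\phi_{r'}}\cdot\overline\chi\circ\det$ over $\R_{>0}\GL_2(K)\bs\GL_2(\A)$. It vanishes unless $\pi\cong\pi'\otimes\chi$. Such an isomorphism implies $\Ad\rho\cong\Ad\rho'$ by Chebotarev's theorem. Isomorphic orthogonal representations of a finite group are conjugate under the orthogonal group, and $\mathrm O_3(\C)=\{\pm1\}\times\SO_3(\C)$. So $r$ and $r'$ are then conjugate. For distinct classes we conclude that $H=0$, and the case $g=1$ gives the orthogonality.

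Now let $r=r'$. If $\pi\cong\pi\otimes\chi$, then $\chi^2=1$ and $\rho\cong\rho\otimes\chi$. Hence $\chi$ occurs in $1\oplus\Ad\rho$, which forces $\chi=1$. So $H$ is constant, and
\begin{equation}\label{eq:mean}
\|\phi_r\|^2=\vol\big(G(K)\bs G(\A)\big)\,M_r,
\end{equation}
where $M_r$ is the mean value of $|\phi_r|^2$ over $\PGL_2(K)\bs\PGL_2(\A)$.

We compute $M_r$ by the Rankin--Selberg method (cf.\ \cite[\S3.8]{Bu}). Let $d^\times y$ be the measure on $\A^\times$ which is $dy/|y|$ at real places and gives each $\OO_v^\times$ measure $1$. By the class number formula, the group of idele classes of norm one has volume
\[
\kappa=D^{1/2}\Res_{s=1}\zeta_K(s).
\]
Use the coordinates $n(x)a(y)k$ on $\PGL_2(\A)$, with $k\in\SO_2(\R)^d\times\prod_{v<\infty}\widetilde C_v$. For this computation only, take the Haar measure $|y|^{-1}dx\,d^\times y\,dk$ in which $K\bs\A$ and the compact group have measure $1$, and let $V$ be the volume of $\PGL_2(K)\bs\PGL_2(\A)$. The Eisenstein series $E(g,s)$ formed from $|y|^s$ has the constant residue $\kappa/V$ at $s=1$. Since $|\phi_r|$ does not depend on $k$, unfolding and \eqref{eq:CS} give
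\begin{align*}
\int|\phi_r(g)|^2E(g,s)\,dg&=\int_{\A^\times}|W_r(a(y))|^2|y|^{s-1}\,d^\times y\\
&=\Big(\frac{\Gamma(s)}{(4\pi)^s}\Big)^d\,\frac{\zeta_K(s)L(s,\Ad\rho)}{\zeta_K(2s)}.
\end{align*}
The residue of the left side at $s=1$ is $\kappa M_r$. Therefore
\[
M_r=\frac{L(1,\Ad\rho)}{(4\pi)^d\,\zeta_K(2)\,D^{1/2}}.
\]

As $\pi$ has no self-twist, $L(s,\Ad\rho)$ is entire by Gelbart--Jacquet \cite{GJ}. Viewed over $\Q$, it is an Artin $L$-function of degree $3d$ and conductor $D^3$. It is $O(1)$ on the line $\Re s=1+\eps$, so the functional equation and the Phragm\'en--Lindel\"of principle give $L(1,\Ad\rho)\ll D^\eps$. The lemma now follows from \eqref{eq:vol} and \eqref{eq:mean}.
\end{proof}

\section{Relations between Hecke eigenvalues}

The following identities are those of Duke \cite{Du}, in our normalisation.

\begin{lem}\label{lem:relation}
Let $r\in\RR(K)$, and let $\fp$ be a prime ideal. If $r$ has image $A_5$, then
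\[
\lambda_r(\fp^6)-\lambda_r(\fp^4)-\lambda_r(\fp)=1.
\]
If $r$ has image $A_4$ or $S_4$, then
\[
\lambda_r(\fp^4)-\lambda_r(\fp^2)-\lambda_r(\fp)=1.
\]
\end{lem}

\begin{proof}
Put $s_l=\xi_\fp^{\,l}+\xi_\fp^{-l}$. By \eqref{eq:lambda}, the two claims are $s_6+s_5-s_1=2$ and $s_4+s_3-s_1=2$.

In the first case $\xi_\fp$ has order $1$, $2$, $3$ or $5$. If $\xi_\fp^6=1$, then $s_6=2$ and $s_5=s_1$. If $\xi_\fp^5=1$, then $s_5=2$ and $s_6=s_1$. In the second case $\xi_\fp^4=1$ or $\xi_\fp^3=1$, and the same argument applies.
\end{proof}

\section{Poincar\'e series and the Kuznetsov formula}

At a real place let
\[
F_v\big(n(x)t(\sqrt y)k_\theta\big)=e(x)\,\mathbf 1_{[1,2]}(y)\,e^{i\theta}.
\]
At a finite place and for $j\ge0$, let $F_{v,j}$ be the function supported on $U(K_v)t(\varpi^j)C_v$ with
\[
F_{v,j}\big(n(x)t(\varpi^j)k\big)=\psi_v(x)\,q^{-j},\qquad k\in C_v.
\]
This is well defined because $\psi_v$ is trivial on $\varpi^{2j}\delta^{-1}\OO_v$. For a non-zero integral ideal $\fa$ we put
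\[
F_\fa=\prod_{v\mid\infty}F_v\prod_{v<\infty}F_{v,v(\fa)},\qquad
\mathcal P_\fa(g)=\sum_{\sigma\in U(K)\bs G(K)}F_\fa(\sigma g).
\]
The function $F_\fa$ is bounded and has compact support modulo $U(K)$. So $\mathcal P_\fa$ is bounded and compactly supported on $G(K)\bs G(\A)$, and all the unfoldings below converge absolutely.

\begin{lem}\label{lem:spectral}
Let $c_0=\int_1^2y^{-3/2}e^{-2\pi y}\,dy$. For $r\in\RR(K)$ we have
\[
\langle\phi_r,\mathcal P_\fa\rangle=c_0^d\,D^{-1/2}\lambda_r(\fa).
\]
\end{lem}

\begin{proof}
By unfolding and \eqref{eq:Whit},
\[
\langle\phi_r,\mathcal P_\fa\rangle=D^{-1/2}\int_{U(\A)\bs G(\A)}W_r(g)\overline{F_\fa(g)}\,dg.
\]
Each real place contributes $c_0$ by \eqref{eq:Winf}. By \eqref{eq:Wfin}, a finite place with $v(\fa)=j$ contributes $q^{2j}\cdot q^{-j}\lambda_r(\fp^j)\cdot q^{-j}=\lambda_r(\fp^j)$.
\end{proof}

\begin{lem}\label{lem:geometric}
Let $A=\Nm(\fa\fb)$. Then
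\[
D^2\,|\langle\mathcal P_\fa,\mathcal P_\fb\rangle|\ll D^{3/2}\,\mathbf 1_{\fa=\fb}+A^\eps\big(A^{1/2}+D^{5/4}\big).
\]
\end{lem}

\begin{proof}
Unfolding $\mathcal P_\fb$ gives
\[
\langle\mathcal P_\fa,\mathcal P_\fb\rangle=\int_{U(K)\bs G(\A)}\ \sum_{\sigma\in U(K)\bs G(K)}F_\fa(\sigma g)\overline{F_\fb(g)}\,dg.
\]
By the Bruhat decomposition, we may let $\sigma$ run through the elements $t(y)$ with $y\in K^\times$ and the elements $w_cn(x)$ with $c\in K^\times$, $x\in K$.

For $\sigma=t(y)$, replacing $g$ by $n(x)g$ multiplies the integrand by $\psi((y^2-1)x)$. Integration over $K\bs\A$ therefore leaves only $y=\pm1$. The supports of $F_\fa$ and $F_\fb$ are stable under $-1$, and they are disjoint unless $\fa=\fb$. Each $F_{v,j}$ has norm $1$ on $U(K_v)\bs G(K_v)$. So these terms contribute $O(D^{-1/2}\mathbf 1_{\fa=\fb})$ to the inner product.

In the other terms we unfold the sum over $x$. This gives
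\[
\sum_{c\in K^\times}\int_{G(\A)}F_\fa(w_cg)\overline{F_\fb(g)}\,dg=\sum_{c\in K^\times}\prod_vI_v(c),
\]
where $I_v(c)$ is the corresponding integral over $G(K_v)$.

Let $v$ be real and $g=n(x)t(\sqrt y)k_\theta$. The integrand has modulus at most $1$. It vanishes unless $1\le y\le2$ and $y\ge c_v^2(x^2+y^2)$. These conditions imply $|c_v|\le1$ and $|x|\le\sqrt2/|c_v|$. Hence
\begin{equation}\label{eq:Iinf}
|I_v(c)|\le\sqrt2\,|c_v|^{-1}\,\mathbf 1_{|c_v|\le1}.
\end{equation}

Let $v$ be finite, and put $i=v(\fa)$, $j=v(\fb)$. Then
\[
I_v(c)=q^{j}\int_{K_v}F_{v,i}\big(w_cn(x)t(\varpi^j)\big)\psi_v(-x)\,dx.
\]
Write $c=\delta\gamma\varpi^{-i-j}$ and substitute $x=\varpi^{2j}z/(\delta\gamma)$. We have $dx=q^{v(\gamma)-2j}dz$, where $dz$ gives $\OO_v$ measure $1$, and
\[
w_cn(x)t(\varpi^j)=\begin{pmatrix}0&-\varpi^i/(\delta\gamma)\\ \varpi^{-i}\delta\gamma&\varpi^{-i}z\end{pmatrix}.
\]
This matrix lies in the support of $F_{v,i}$ exactly when $\gamma\OO_v+z\OO_v=\OO_v$. In that case choose $k\in C_v$ with bottom row $(\delta\gamma,z)$. Its upper left entry $\bar z$ satisfies $z\bar z\equiv1\pmod\gamma$. Comparing upper left entries, we find
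\[
w_cn(x)t(\varpi^j)=n\Big(-\frac{\varpi^{2i}\bar z}{\delta\gamma}\Big)\,t(\varpi^i)\,k.
\]
Thus $I_v(c)=0$ unless $\gamma\in\OO_v$. For $\gamma\in\OO_v$ we obtain
\begin{equation}\label{eq:Ifin}
\begin{aligned}
I_v(c)&=q^{v(\gamma)-i-j}\int_{\gamma\OO_v+z\OO_v=\OO_v}\psi_v\Big(-\frac{\varpi^{2j}z+\varpi^{2i}\bar z}{\delta\gamma}\Big)\,dz\\
&=q^{-i-j}\,S_v(\varpi^{2j},\varpi^{2i};\gamma),
\end{aligned}
\end{equation}
where we replaced $z$ by $-z$ in the last step.

By \eqref{eq:Iinf} and \eqref{eq:Ifin}, the product $\prod_vI_v(c)$ vanishes unless $c\in\fd(\fa\fb)^{-1}$ and $|c_v|\le1$ at all real places. For such $c$ it is
\[
\ll\frac{|\Kl(\fa,\fb;c)|}{A\,|\Nm c|}.
\]
Lemma \ref{lem:Klsum} completes the proof.
\end{proof}

\section{Proof of theorems}

All the results stated in the introduction follow from one mean value estimate.

\begin{prp}\label{prp:sieve}
Let $X\ge1$, and let $x_\fa$ be complex numbers indexed by the non-zero integral ideals of norm at most $X$. Then
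\[
\sum_{r\in\RR(K)}\Big|\sum_\fa x_\fa\lambda_r(\fa)\Big|^2
\ll(DX)^\eps\Big(D^{3/2}\sum_\fa|x_\fa|^2+\big(X+D^{5/4}\big)\Big(\sum_\fa|x_\fa|\Big)^2\Big).
\]
\end{prp}

\begin{proof}
Put $\mathcal P=\sum_\fa\overline{x_\fa}\,\mathcal P_\fa$. By Lemmas \ref{lem:norm} and \ref{lem:spectral} and Bessel's inequality, the left side is
\[
\ll D^{2+\eps}\sum_{r\in\RR(K)}\frac{|\langle\phi_r,\mathcal P\rangle|^2}{\|\phi_r\|^2}\le D^{2+\eps}\|\mathcal P\|^2.
\]
We expand $\|\mathcal P\|^2$ and apply Lemma \ref{lem:geometric}, in which $A\le X^2$.
\end{proof}

The case $X=1$ is the bound \eqref{eq:trivial}.

\begin{proof}[Proof of Theorem \ref{thm:P}]
We first count the $r$ with image $A_5$. For every prime ideal $\fp$ of norm at most $P$ put $x_{\fp^6}=1$ and $x_{\fp^4}=x_\fp=-1$, and let all other $x_\fa$ be zero. By Lemma \ref{lem:relation}, each such $r$ satisfies
\[
\sum_\fa x_\fa\lambda_r(\fa)=\pi_K(P),
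\]
while $\sum_\fa|x_\fa|=\sum_\fa|x_\fa|^2=3\pi_K(P)$. We apply Proposition \ref{prp:sieve} with $X=P^6$, discard the other $r$, and divide by $\pi_K(P)^2$. The images $A_4$ and $S_4$ are treated in the same way, using the second identity of Lemma \ref{lem:relation}. Altogether
\[
|\RR(K)|\ll(DP)^\eps\Big(\frac{D^{3/2}}{\pi_K(P)}+P^6+D^{5/4}\Big).
\]
Since $\pi_K(P)\le dP$, we have
\[
\frac{D^{3/2}}{\pi_K(P)}+P^6\ge\Big(\frac{D^{3/2}}{dP}\Big)^{6/7}(P^6)^{1/7}\gg D^{9/7}.
\]
As $9/7>5/4$, the term $D^{5/4}$ can be dropped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every rational prime $p\le P^{1/d}$ lies under a prime ideal of norm at most $P$. Hence $\pi_K(P)\gg P^{1/d}/\log P$ for $P\ge2^d$. We take $P=2^dD^{3d/(12d+2)}$ in Theorem \ref{thm:P}. Both terms are then $O(D^{9d/(6d+1)+\eps})$, and
\[
\frac{9d}{6d+1}=\frac32-\frac{3}{12d+2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:97}]
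By \eqref{eq:trivial} we may assume that $D$ is large. By Theorem \ref{thm:P} it is enough to find $P\asymp D^{3/14}$ with $\pi_K(P)\gg P/\log P$.

In (a), the explicit formula for $\zeta_K$ (see \cite[Chapter 5]{IK}) gives
\[
\sum_{\Nm\fp\le P}\log\Nm\fp=P+O_{d,\eta}\big(P^{1-\eta}\log^2(DP)\big).
\]
So we may take $P=D^{3/14}$.

For (b) we use the quadratic large sieve of Heath-Brown \cite[Corollary 2]{HB}. It states that for all complex numbers $a_n$,
\[
\sum_\chi\Big|\sum_{n\le N}a_n\chi(n)\Big|^2\ll_\eps(XN)^\eps(X+N)\sum_{n_1n_2\text{ a square}}|a_{n_1}a_{n_2}|,
\]
where $\chi$ runs through the real primitive characters of conductor at most $X$.

Let $X$ be a large power of $2$, put $P=X^{3/14}$, and let $\Pi$ be the number of rational primes up to $P$. Call a real quadratic field of discriminant $D\in(X/2,X]$ exceptional if its character $\chi_D$ satisfies
\[
\Big|\sum_{p\le P}\chi_D(p)\Big|>\frac\Pi2.
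\]
If $K$ is not exceptional, then $\pi_K(P)\ge\sum_{p\le P}(1+\chi_D(p))\ge\Pi/2$, as required.

To count the exceptional fields, we apply the large sieve to the fifth power of $\sum_{p\le P}\chi(p)$, with $N=P^5\ge X$. A product of ten primes is a square only if the primes can be matched in equal pairs. The sum over $n_1,n_2$ is therefore $O(P^5)$, and
\[
\sum_\chi\Big|\sum_{p\le P}\chi(p)\Big|^{10}\ll X^\eps P^{10}.
\]
So there are $O(X^\eps)$ exceptional fields in this range. Summing over the dyadic ranges proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
The space $S_1(K,\omega)$ has a basis of Hecke eigenforms, and each of them is determined up to a scalar by its eigenvalues. By Rogawski--Tunnell and Wiles \cite{RT,Wi}, these eigenvalues are the Frobenius traces of an irreducible two-dimensional Artin representation $\rho$. This representation has determinant $\omega$, is unramified at all finite places, and is odd at all real places. It remains to count such $\rho$.

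Suppose first that the projective image of $\rho$ is $A_4$, $S_4$ or $A_5$. Then $\rho$ defines an element of $\RR(K)$. Two such representations with the same class in $\RR(K)$ differ by a character. This character is unramified at all finite places, and its square is trivial because the determinants agree. So there are at most $h_2|\RR(K)|$ of them.

Otherwise the projective image is dihedral. Then $\rho$ is induced from a character of the narrow class group of a quadratic extension $M/K$ which is unramified at all finite places. There are fewer than $h_2$ choices for $M$. Each has degree $2d$ and discriminant $\pm D^2$, so its narrow class number is $O(D^{1+\eps})$ by Landau's bound. Hence
\[
\dim S_1(K,\omega)\ll h_2\big(|\RR(K)|+D^{1+\eps}\big),
\]
and Theorem \ref{thm:main} gives the first claim. For real quadratic fields, genus theory gives $h_2\ll D^\eps$.
\end{proof}

\begin{thebibliography}{99}

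\bibitem{Al} B. Alberts, \emph{Inertial multiplicity bounds for two dimensional projective representations and bounds for the number of $\mathrm{PSL}_2(\mathbb F_q)$ and $\mathrm{PGL}_2(\mathbb F_q)$ number fields}, arXiv:2609.10245.

\bibitem{BG} M. Bhargava and E. Ghate, \emph{On the average number of octahedral newforms of prime level}, Math. Ann. \textbf{344} (2009), 749--768.

\bibitem{Bu} D. Bump, \emph{Automorphic forms and representations}, Cambridge University Press, 1997.

\bibitem{Du} W. Duke, \emph{The dimension of the space of cusp forms of weight one}, Int. Math. Res. Not. (1995), no. 2, 99--109.

\bibitem{EV} J. Ellenberg and A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007), Art. ID rnm002.

\bibitem{FHMM} M. Fr\k{a}czyk, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{The density hypothesis for horizontal families of lattices}, Amer. J. Math. \textbf{146} (2024), 107--160.

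\bibitem{vdG} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 471--542.

\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Kl} J. Kl\"uners, \emph{The number of $S_4$-fields with given discriminant}, Acta Arith. \textbf{122} (2006), 185--194.

\bibitem{La} R. P. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Studies 96, Princeton University Press, 1980.

\bibitem{MV} P. Michel and A. Venkatesh, \emph{On the dimension of the space of cusp forms associated to $2$-dimensional complex Galois representations}, Int. Math. Res. Not. (2002), no. 38, 2021--2027.

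\bibitem{OAI} OpenAI, \emph{A power saving for polynomial differences at prime arguments}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PTW} L. Pierce, C. Turnage-Butterbaugh and M. M. Wood, \emph{On a conjecture for $\ell$-torsion in class groups of number fields: from the perspective of moments}, Math. Res. Lett. \textbf{28} (2021), 575--621.

\bibitem{PS} V. Pilloni and B. Stroh, \emph{Surconvergence, ramification et modularit\'e}, Ast\'erisque \textbf{382} (2016), 195--266.

\bibitem{RT} J. Rogawski and J. Tunnell, \emph{On Artin $L$-functions associated to Hilbert modular forms of weight one}, Invent. Math. \textbf{74} (1983), 1--42.

\bibitem{Se} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, in: Algebraic number fields (Durham, 1975), Academic Press, 1977, 193--268.

\bibitem{Tu} J. Tunnell, \emph{Artin's conjecture for representations of octahedral type}, Bull. Amer. Math. Soc. (N.S.) \textbf{5} (1981), 173--175.

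\bibitem{We} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\bibitem{Wi} A. Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. \textbf{94} (1988), 529--573.

\end{thebibliography}

\end{document}
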